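\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
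\DeclareMathOperator{\diag}{diag}

\title[The Number and the Size of Adjoint Orbits]{The Number and the Size of Adjoint Orbits of General Linear Groups over Finite Quotients of Compact Discrete Valuation Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\oo$ be a compact discrete valuation ring of characteristic $0$ with maximal ideal $\pp$ and residue field $\F_q$. This paper determines, for large $n$, the rate at which the number of similarity classes of $n\times n$ matrices over $\oo/\pp^r$ grows with $r$. The main result is that this number is $q^{(1/12+o(1))n^2r}$, so that the abscissa of convergence of the similarity class zeta function is asymptotic to $n^2/12$. Moreover, almost all conjugacy classes of $G=\GL_n(\oo/\pp^r)$ have cardinality $|G|^{2/3+o(1)}$ and almost all irreducible characters have degree $|G|^{1/3+o(1)}$. As an application, the log canonical threshold of the scheme of pairs of commuting matrices is shown to be asymptotic to $11n^2/12$.
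\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Throughout, $\oo$ is a compact discrete valuation ring of characteristic $0$, with maximal ideal $\pp$ and residue field $\F_q$, and $\oo_r=\oo/\pp^r$. We write $a_n(\oo_r)$ for the number of adjoint orbits of $\GL_n(\oo_r)$ on $\gl_n(\oo_r)$, and $k_n(\oo_r)$ for the number of conjugacy classes of $\GL_n(\oo_r)$. The growth of these numbers in $r$ is measured by the abscissa of convergence $\alpha^{\mathrm{sc}}_n(\oo)$ of the \emph{similarity class zeta function}
\[
\zeta^{\mathrm{sc}}_{\gl_n(\oo)}(s)=\sum_{r\in\N}a_n(\oo_r)\,q^{-rs}.
\]
Our first result determines this abscissa asymptotically.

\begin{main}\label{thm:A}
For every $\varepsilon>0$ there is $n_0$ with the following property. For all $n\geq n_0$ and all $\oo$ there is $C>0$ such that
\[
\tfrac14\,q^{\lfloor n/2\rfloor^2\lfloor r/3\rfloor}\leq k_n(\oo_r)\leq a_n(\oo_r)\leq C\,q^{(1/12+\varepsilon)n^2r}\qquad(r\in\N).
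\]
For given $n$ and $\varepsilon$, a single $C$ serves all $\oo$ of sufficiently large residue characteristic. In particular, uniformly in $\oo$,
\[
\lim_{n\to\infty}\frac{\alpha^{\mathrm{sc}}_n(\oo)}{n^2}=\frac1{12}.
\]
\end{main}

The lower bound is essentially due to Larsen and Lubotzky \cite[Section 8]{LL}. What is new is the upper bound, which says that their construction is asymptotically optimal. Our second result locates the orbits that account for the count.

\begin{main}\label{thm:B}
For every $\delta>0$ there is $n_0$ such that the following holds for all $n\geq n_0$ and all $\oo$. The proportion of adjoint orbits in $\gl_n(\oo_r)$ whose cardinality lies outside the interval
\[
\big[\,q^{(2/3-\delta)n^2r},\;q^{(2/3+\delta)n^2r}\,\big]
\]
tends to $0$ exponentially fast as $r\to\infty$. The same is true for the conjugacy classes of $\GL_n(\oo_r)$, and for its irreducible complex characters $\chi$, with $\chi(1)^2$ in place of the cardinality.
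\end{main}

The third result is geometric. Let $\mathcal{C}_n\subseteq\gl_n(\C)^2$ be the commuting scheme, defined by the entries of $[x,y]$. Its \emph{log canonical threshold} $\lct(\mathcal{C}_n)$ is the supremum of the real numbers $\sigma$ for which $\|[x,y]\|^{-2\sigma}$ is locally integrable. The codimension of $\mathcal{C}_n$ is $n^2-n$.

\begin{main}\label{thm:C}
As $n\to\infty$, we have $\lct(\mathcal{C}_n)=(11/12+o(1))\,n^2$.
\end{main}

All the upper bounds for numbers of orbits come from one estimate over the complex numbers. Let $|x|$ be the Euclidean norm of $x\in\gl_n(\C)$.

\begin{main}\label{thm:D}
Let $(c,\alpha)$ be one of the pairs $(15/16,\,1/8)$ and $(33/32,\,1/16)$. For every $\varepsilon>0$ and every sufficiently large $n$ there is $C_n>0$ such that
\[
\int_{|x|<R}\det(1+\ad_x^*\ad_x)^{-c}\,dx\leq C_n\,R^{2(\alpha+\varepsilon)n^2}\qquad(R\geq1).
\]
\end{main}

\subsection{Background and motivation}
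Over a field, similarity is decided by the rational canonical form, and $a_n(\F_q)$ is a polynomial in $q$ of degree $n$. Over $\oo_r$ the classification problem is wild as soon as $r\geq2$ (see Nagorny\u{\i} \cite{Nag}), and explicit results are confined to small parameters. Avni, Onn, Prasad and Vaserstein \cite{AOPV} treated $n\leq3$ for all $r$, while Prasad, Singla and Spallone \cite{PSS} treated $n\leq 4$ for $r=2$. Jambor and Plesken \cite{JP} described the orbits in $\gl_n(\oo_2)$ that lie above a given orbit in $\gl_n(\F_q)$. Zordan \cite{Zor} extended this description to higher levels, for elements admitting a lift with the same shadow. His paper is the starting point of the present one, in which orbits are counted without being parametrized.

\subsubsection{Zeta functions}
Du Sautoy \cite{dS} proved that the generating function of the numbers $k_n(\Z/p^r\Z)$ is rational; see \cite{BDOP} for Chevalley groups. The computations in \cite{AOPV} give $\alpha^{\mathrm{sc}}_n(\oo)=n$ for $n\leq3$, which is what the characteristic polynomials alone contribute. Larsen and Lubotzky \cite{LL} discovered that for large $n$ there are far more classes, and deduced that the representation growth of $\SL_n(\oo)$ has degree bounded away from $0$.

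In the other direction, Aizenbud and Avni \cite{AA} bounded this degree from above, independently of $n$, by relating it to singularities of representation varieties. Budur \cite{Bud} then showed that $\sum_\chi\chi(1)^{-2}$ converges for $\SL_n(\oo)$ when $n\geq2$. By the Cauchy--Schwarz inequality this yields $\alpha^{\mathrm{sc}}_n(\oo)\leq n^2/2+O(1)$, the best upper bound that we can extract from the published literature. On the geometric side, Sethuraman and \v{S}ivic \cite{SS} proved that the jet schemes of $\mathcal{C}_n$ of a given positive order are reducible for large $n$. By Musta\c{t}\u{a}'s formula \cite{Mus}, Theorem~\ref{thm:C} says that the supremum over $r$ of $\frac1r\dim\mathcal{C}_n(\C[t]/t^r)$ is $(13/12+o(1))n^2$.

\subsubsection{The method}
In Theorem~\ref{thm:D} the radius $R$ tends to infinity while $n$ is fixed. Berndtsson's complex version of Pr\'ekopa's theorem \cite{Ber} allows us to reverse the order of the limits; convexity in a scale parameter is exploited in a similar way in \cite{BL}. For fixed $R$ and large $n$ we group matrices according to their moments, as in Voiculescu's theory of microstates \cite{Voi}. This lets us replace the operator $u\mapsto xu-ux$ with $u\mapsto xu-uy$, for a fixed matrix $y$. We then move the eigenvalues of $x$ to infinity one at a time, until only a Gindikin--Karpelevich integral is left. This argument applies when the eigenvalues are evenly spread on a circle, and a separate argument shows that this is the worst case.

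\subsection{Organization of the paper}
Section~\ref{sec:prel} collects the analytic tools. Section~\ref{sec:complex} is devoted to complex matrices with prescribed eigenvalues, and ends with the proof of Theorem~\ref{thm:D}. In Section~\ref{sec:appl} we return to the rings $\oo_r$ and deduce Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\subsection{Notation}
We set $\N=\{1,2,\dots\}$. The operator norm of a complex matrix $x$ is $\|x\|$ and its singular values are $\sigma_1(x)\geq\sigma_2(x)\geq\cdots$. A vector $\gamma\in\C^n$ is identified with a diagonal matrix. We put $\Delta(\gamma)=\prod_{i<j}(\gamma_i-\gamma_j)$ and call $\gamma$ \emph{regular} if $\Delta(\gamma)\neq0$. The vector $\omega\in\C^n$ lists the $n$-th roots of unity; note that $|\Delta(\omega)|\geq1$.

The space of strictly upper triangular complex $n\times n$ matrices is $\nn$, and $N=1+\nn$. Both carry the measure which in each entry is $n/\pi$ times Lebesgue measure. We abbreviate plurisubharmonic to \emph{psh}. Constants written $C_n$ may depend on $n$ but never on $R$, and constants may change from line to line.

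\section{Integrals of Plurisubharmonic Weights}\label{sec:prel}
\subsection{Preliminaries on plurisubharmonic functions}
Let $\mathbb{T}$ be the group of diagonal unitary matrices, acting on $\nn$ and $N$ by conjugation.

\begin{thm}[Berndtsson]\label{thm:ber}
Let $\Omega\subseteq\nn$ be a convex $\mathbb{T}$-invariant open neighbourhood of $0$. Let $\varphi(t,\nu)$ be psh on $\C^k\times\Omega$ and $\mathbb{T}$-invariant in $\nu$. Then
\[
t\mapsto-\log\int_\Omega e^{-\varphi(t,\nu)}\,d\nu
\]
is psh or identically $-\infty$.
\end{thm}
\begin{proof}
By \cite[Theorem 1.1]{Ber} the conclusion holds for $\log K_t(0,0)$, where $K_t$ is the Bergman kernel of $\Omega$ for the weight $e^{-\varphi(t,\cdot)}$. The average over $\mathbb{T}$ of a holomorphic function $f$ on $\Omega$ is the constant $f(0)$, and averaging does not increase the weighted $L^2$-norm. Hence $K_t(0,0)=1/\int_\Omega e^{-\varphi(t,\nu)}d\nu$.
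\end{proof}

Given $\rho>0$, we write $\E_z$ for the mean over the circle $|z|=\rho$, and $\E_\gamma$ for the mean over the torus $|\gamma_1|=\dots=|\gamma_n|=\rho$.

\begin{cor}\label{cor:leading}
Let $\varphi(z,g)=\sum_iw_i\log\|F_i(z,g)\|$ be a finite sum, where $w_i\geq0$ and $F_i$ is a polynomial map from $\C\times N$ to a normed space. Suppose that $F_i$ has degree $d_i$ in $z$ and that $\|F_i\|$ is $\mathbb{T}$-invariant in $g$. Let $\widehat\varphi(g)$ be obtained by replacing each $F_i$ with its coefficient of $z^{d_i}$. Then
\[
\E_z\log\int_Ne^{-\varphi(z,g)}\,dg\leq\log\int_Ne^{-\widehat\varphi(g)}\,dg-\Big(\sum_iw_id_i\Big)\log\rho.
\]
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:ber} to $\sum_iw_i\log\|t^{d_i}F_i(1/t,g)\|$, and compare the value at $t=0$ with the mean over $|t|=1/\rho$.
\end{proof}

The next result is the case of a point in \cite[Theorem 4.4.3]{Hor}, combined with the mean value inequality on balls of radius $1$.

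\begin{thm}[H\"ormander]\label{thm:hor}
Let $w$ be psh and $\lambda$-Lipschitz on $\C^k$, and let $z^0\in\C^k$. There is an entire function $f$ such that $|f(z^0)|^2=e^{w(z^0)}$ and
\[
|f(z)|^2\leq C\,e^{w(z)}(1+|z-z^0|)^{6k}\qquad(z\in\C^k),
\]
where $C$ depends only on $k$ and $\lambda$.
\end{thm}

\subsection{Integration formulae}
Let $f\geq0$ be a Borel function on $\gl_n(\C)$, invariant under unitary conjugation. For regular $\gamma$, the map $g\mapsto g\gamma g^{-1}-\gamma$ is a bijection from $N$ to $\nn$ with constant Jacobian, and
\begin{equation}\label{eq:jacobian}
\int_\nn f(\gamma+\nu)\,d\nu=|\Delta(\gamma)|^2\int_Nf(g\gamma g^{-1})\,dg.
\end{equation}
By the Iwasawa decomposition, the integral on the right is the orbital integral of $f$ at $\gamma$. Hence \emph{both sides are symmetric in the entries of $\gamma$}. Weyl's integration formula takes the form
\begin{equation}\label{eq:weyl}
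\int_{\gl_n(\C)}f(x)\,dx=C_n\int_{\C^n}|\Delta(\gamma)|^2\int_\nn f(\gamma+\nu)\,d\nu\,d\gamma.
\end{equation}

For $g\in N$, let $v_j(g)$ be the norm of the wedge product of the last $n-j$ columns of $g$. For $0<\varepsilon\leq1$, the Gindikin--Karpelevich formula for $\SL_n(\C)$ (see \cite[Chapter IV, \S6]{Hel}) gives
\begin{equation}\label{eq:GK}
\int_N\prod_{j=1}^{n-1}v_j(g)^{-2-2\varepsilon}\,dg=\prod_{i<j}\frac{n}{\varepsilon(j-i)}\leq(e/\varepsilon)^{n^2}.
\end{equation}
Finally, there is an absolute constant $C$ such that
\begin{equation}\label{eq:ball}
\vol\{\nu\in\nn\mid\|\nu\|<1\}\geq C^{-n^2}.
\end{equation}
Indeed, for $C$ large, an element of $\nn$ with independent Gaussian entries of variance $1/(Cn)$ has norm less than $1$ with probability at least $1/2$.

\subsection{Singular values}
For a linear map $T$ between Hermitian spaces let $H(T)=\det(1+T^*T)$. In orthonormal bases, this is the sum of the squared moduli of all minors of $T$, the empty minor included. Two consequences will be used. If $T$ is block triangular, then $H(T)$ is at least the product of the values of $H$ on the diagonal blocks. If $T$ is invertible, then $H(T)=|\det T|^2H(T^{-1})$.

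For $x,y\in\gl_n(\C)$ we define
\begin{gather*}
\Phi(x,y)=\log H(x\otimes1-1\otimes y^{\mathsf T}),\qquad\Phi(x)=\Phi(x,x)=\log H(\ad_x),\\
S_j(x)=\sum_{i\leq j}\log\max\{1,\sigma_i(x)\}=\max_{0\leq i\leq j}\log\|\Lambda^ix\|.
\end{gather*}
These functions are psh, and invariant under unitary conjugation of each argument. With respect to the operator norm, $\Phi(x,y)$ is $n^2$-Lipschitz in each argument and $S_j$ is $n$-Lipschitz. The function $\Phi(x)$ does not change if we add a scalar to $x$, or multiply $x$ by a scalar of modulus $1$. As $\ad_{\gamma+\nu}$ is triangular in the basis of elementary matrices,
\begin{equation}\label{eq:disc}
\Phi(\gamma+\nu)\geq4\log|\Delta(\gamma)|\qquad(\nu\in\nn).
\end{equation}

\begin{lem}\label{lem:mean}
Let $1\leq j<n$ and $u=\min\{j,n-j\}$. For every $y\in\gl_n(\C)$,
\[
\E_z\,S_{n-u}(z-y)\geq S_j(y)+(n-u-j)\log\rho.
\]
\end{lem}
\begin{proof}
For $j\geq n/2$ this is the mean value inequality. Let $j<n/2$, and choose $i\leq j$ with $S_j(y)=\log\|\Lambda^iy\|$. Let $V$ and $W$ be spanned by the first $i$ right and left singular vectors of $y$ respectively. Let $E$ be a subspace of $(V+W)^\perp$ of dimension $n-2j$. Since $(z-y)V\subseteq V+W$, the compression of $z-y$ to a map $V\oplus E\to W\oplus E$ is block triangular. Its determinant is therefore $f_1(z)f_2(z)$, where $f_1$ is a polynomial with $|f_1(0)|=\|\Lambda^iy\|$ and $f_2$ is monic of degree $n-2j$. This determinant is a minor of size at most $n-j$, and we conclude by Jensen's formula.
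\end{proof}

\begin{lem}\label{lem:cells}
For every $R>0$ there is $K\in\N$ with the following property. For each $n$, the ball $\|x\|\leq R$ in $\gl_n(\C)$ has a partition into at most $K$ Borel sets such that $|\Phi(x,y)-\Phi(x',y')|\leq3n^2$ whenever $x,y,x',y'$ lie in the same part.
\end{lem}
\begin{proof}
Choose a polynomial $P$ with $|P(t)-\log(1+t)|\leq1$ on $[0,4R^2]$, and let $T=x\otimes1-1\otimes y^{\mathsf T}$. Then $n^{-2}\Phi(x,y)$ is within $1$ of $n^{-2}\tr P(T^*T)$. The latter is a bilinear expression, independent of $n$, in the normalized traces of finitely many words in $x,x^*$ and in $y,y^*$. These traces are bounded in terms of $R$, so it suffices to partition their range into small enough pieces.
\end{proof}

\section{Complex Matrices with Prescribed Eigenvalues}\label{sec:complex}
\subsection{Moving the eigenvalues to infinity}
In this subsection $y\in\gl_n(\C)$ is fixed. For $g\in N$ we write
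\[
x=g\gamma g^{-1}=\sum_{k}\gamma_kP_k,
\]
where the $P_k$ are projections of rank one depending polynomially on $g$.

The matrix $\Lambda^jx$ has degree at most $1$ in each $\gamma_k$. For $i\leq j$, let $X_{j,i}$ be its coefficient of $\gamma_1\cdots\gamma_i$. Then $X_{j,j}=\Lambda^j(P_1+\dots+P_j)$. The wedge product of the first $j$ columns of $g$ has norm $1$. By Jacobi's formula for complementary minors, that of the first $j$ rows of $g^{-1}$ has norm $v_j(g)$. Therefore
\begin{equation}\label{eq:X}
\|X_{j,j}\|=v_j(g).
\end{equation}

Let $Y_0$ be the vector of all minors of $T=x\otimes1-1\otimes y^{\mathsf T}$. As $P_k\otimes1$ has rank $n$, this vector has degree at most $n$ in each $\gamma_k$. Let $Y_i$ be its coefficient of $\gamma_1^n\cdots\gamma_i^n$, and put $\Phi_i=\log|Y_i|^2$. Thus $\Phi_0=\Phi(x,y)$, and $\Phi_i$ is a function of $g$ and $\gamma_{i+1},\dots,\gamma_n$.

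\begin{lem}\label{lem:limit}
For $1\leq i<n$ and $0\leq u\leq n$,
\[
\Phi_i\geq2u\log v_i(g)+2\sum_{k>i}S_{n-u}(\gamma_k-y).
\]
\end{lem}
\begin{proof}
By continuity we may assume that the inverses $G_k=(\gamma_k-y^{\mathsf T})^{-1}$ exist. Then $T^{-1}=\sum_kP_k\otimes G_k$. Letting $\gamma_1,\dots,\gamma_i$ tend to infinity in $H(T)=|\det T|^2H(T^{-1})$, we find
\[
e^{\Phi_i}=\prod_{k>i}|\det(\gamma_k-y)|^2\cdot H\Big(\sum_{k>i}P_k\otimes G_k\Big).
\]
Write the matrix of the last $n-i$ columns of $g$ as $Qb$, where $Q$ has orthonormal columns and $b$ is upper triangular with positive diagonal entries $b_{i+1},\dots,b_n$. Their product is $v_i(g)$. Moreover $b_k\geq1$, because the $k$-th column of $g$ has an entry $1$ in a row where the previous columns vanish. The last $n-i$ rows of $g^{-1}$ form a matrix $(0\;\,b')$ with $b'$ upper unitriangular. Hence $\sum_{k>i}P_k\otimes G_k$ has the same non-zero singular values as
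\[
(b\otimes1)\diag(G_{i+1},\dots,G_n)(b'\otimes1),
\]
which is block triangular with diagonal blocks $b_kG_k$. It follows that
\[
e^{\Phi_i}\geq\prod_{k>i}\prod_{m=1}^n\big(b_k^2+\sigma_m(\gamma_k-y)^2\big).
\]
We bound the factors with $m>n-u$ from below by $b_k^2$, and the remaining ones by $\max\{1,\sigma_m(\gamma_k-y)^2\}$.
\end{proof}

Now fix $0<\varepsilon\leq1$ and $h,l\in\N$ such that $\cJ=\{j\in\N\mid h<j<n-l\}$ is not empty. We set
\[
u_j=\min\{j,n-j\},\qquad U=\sum_{j\in\cJ}u_j,\qquad L=\frac{l(l+1)}2,\qquad\theta=\frac{|\cJ|}U,
\]
and $s(z)=U^{-1}\sum_{j\in\cJ}S_{n-u_j}(z-y)$. Summing Lemma~\ref{lem:limit} over $u=u_j$ for $j\in\cJ$, we obtain
\begin{equation}\label{eq:average}
\theta\,\Phi_i\geq2\log v_i(g)+2\sum_{k>i}s(\gamma_k).
\end{equation}
Let $w_j=1+\varepsilon$ for $1\leq j<n-l$ and $w_j=\varepsilon$ for $n-l\leq j<n$. We define
\begin{equation}\label{eq:phi}
\varphi(x)=2\sum_{j=1}^{n-1}w_j\log\|\Lambda^jx\|+\theta l\,\Phi(x,y).
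\end{equation}

\begin{prop}\label{prop:infinity}
For every $\rho>0$,
\begin{multline*}
\E_\gamma\log\int_Ne^{-\varphi(g\gamma g^{-1})}\,dg\\
\leq n^2\log(e/\varepsilon)-2\Big(\sum_{j=1}^{n-1}jw_j+\theta n(ln-L)\Big)\log\rho-2L\,\E_zs(z).
\end{multline*}
\end{prop}
\begin{proof}
Put $l_i=\min\{l,n-i\}$ and, for $0\leq i<n$,
\[
\varphi_i=2(1+\varepsilon)\sum_{j\leq i}\log v_j(g)+2\sum_{i<j<n}w_j\log\|X_{j,i}\|+\theta l_{i+1}\Phi_i.
\]
Let $I_i=\E_\gamma\log\int_Ne^{-\varphi_i}dg$. These means exist in $(-\infty,\infty]$, since $\varphi_i$ is bounded above on compact sets. We have to estimate $I_0$, and $I_{n-1}\leq n^2\log(e/\varepsilon)$ by \eqref{eq:GK}.

Let $1\leq i<n$. We apply Corollary~\ref{cor:leading} to $\varphi_{i-1}$ in the variable $z=\gamma_i$. The weighted sum of the degrees is $2\sum_{j\geq i}w_j+2\theta nl_i$. If $i<n-l$, then $l_i=l_{i+1}$ and $w_i=1+\varepsilon$, so $\widehat\varphi_{i-1}=\varphi_i$ by \eqref{eq:X}. If $i\geq n-l$, then $l_i=l_{i+1}+1$ and $w_i=\varepsilon$, so \eqref{eq:X} and \eqref{eq:average} give
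\[
\widehat\varphi_{i-1}=\varphi_i+\theta\Phi_i-2\log v_i(g)\geq\varphi_i+2\sum_{k>i}s(\gamma_k).
\]
The last sum does not depend on $g$ and can be taken out of the integral. Consequently
\[
I_{i-1}\leq I_i-2\Big(\sum_{j\geq i}w_j+\theta nl_i\Big)\log\rho-
\begin{cases}0&\text{if }i<n-l,\\2(n-i)\,\E_zs(z)&\text{if }i\geq n-l.\end{cases}
\]
It remains to add these inequalities, noting that $\sum_{i=1}^{n-1}l_i=ln-L$.
\end{proof}

\subsection{Eigenvalues on a circle}
For the rest of the section, $(c,\alpha)$ is one of the two pairs in Theorem~\ref{thm:D}. We put
\[
\beta=\frac18-\frac\alpha2,\qquad\text{so that}\qquad c=1+\beta-\alpha,
\]
and we define
\[
J_R(\gamma)=\int_{\nu\in\nn,\ \|\nu\|<R}e^{-c\,\Phi(\gamma+\nu)}\,d\nu.
\]
We first estimate $J_R(\rho\omega)$ when $R$ is fixed and $n$ is large.

\begin{prop}\label{prop:fixed}
For every $0<\varepsilon\leq1$ there is $C>0$ with the following property. For every $R\geq1$ there is $n_1$ such that
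\[
\rho^{n^2}J_R(\rho\omega)\leq C^{n^2}R^{(2\alpha+\varepsilon)n^2}\qquad(n\geq n_1,\ 1\leq\rho\leq R).
\]
\end{prop}
\begin{proof}
Within this proof, $C$ depends only on $\varepsilon$. We write $A\lesssim B$ if $A\leq B+Cn^2$ whenever $n$ is large enough in terms of $R$ and $\varepsilon$. In particular, terms of size $o(n^2)\log(3R)$ can be ignored.

Let $h=\lfloor n\sqrt{2\alpha}\rfloor$ and $l=\lfloor n\sqrt{2\beta}\rfloor$. Both are at most $n/2$. Since $\sum_{j=1}^{n-1}u_j\sim n^2/4$ and $\alpha+2\beta=1/4$, we have
\begin{equation}\label{eq:areas}
\sum_{j\leq h}j\sim\alpha n^2,\qquad L\sim U\sim\beta n^2.
\end{equation}
The number $c_0=\theta l$ tends to $2(1-\sqrt{2\alpha}-\sqrt{2\beta})/\sqrt{2\beta}$. For the two pairs this limit is, respectively,
\[
2\sqrt2-2<0.83<\frac{15}{16}\qquad\text{and}\qquad\frac{2(4-\sqrt2-\sqrt3)}{\sqrt3}<0.99<\frac{33}{32}.
\]
We may therefore assume that $c_0\leq c$.

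We begin by choosing $y$. Apply Lemma~\ref{lem:cells} to the ball of radius $2R$, and select a part that contributes most to $J_R(\rho\omega)$. Let $\Gamma$ be the set of $\nu\in\nn$ with $\|\nu\|<R$ for which $\rho\omega+\nu$ lies in this part. Put $\Sigma=\sum_{j\in\cJ}S_j$, and choose $y\in\rho\omega+\Gamma$ such that $\Sigma\leq\Sigma(y)+1$ on $\rho\omega+\Gamma$. Then
\begin{equation}\label{eq:cell}
\log J_R(\rho\omega)\lesssim\log\vol\Gamma-c\,\Phi(y).
\end{equation}

Next we bound the left-hand side of Proposition~\ref{prop:infinity} from below. Let $\varphi^+$ be obtained from \eqref{eq:phi} by writing $S_j(x)$ in place of $\log\|\Lambda^jx\|$. Then $\varphi\leq\varphi^+$, and $\varphi^+$ is $Cn^2$-Lipschitz. On $\rho\omega+\Gamma$ we have $S_j\leq j\log(2R)$, and hence $\varphi^+\lesssim M$, where
\[
M=(2\alpha+\varepsilon)n^2\log R+2\Sigma(y)+c_0\Phi(y).
\]
For a regular $\gamma$ on the torus of radius $\rho$, let $d(\gamma)$ be the least value of $\|\gamma'-\rho\omega\|$ as $\gamma'$ runs through the permutations of $\gamma$. By the symmetry of \eqref{eq:jacobian},
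\[
\log\int_Ne^{-\varphi(g\gamma g^{-1})}dg\geq\log\vol\Gamma-M-2\log|\Delta(\gamma)|-C(1+d(\gamma))n^2.
\]
By the Glivenko--Cantelli theorem, $\E_\gamma d(\gamma)/\rho\to0$ as $n\to\infty$. Also $2\,\E_\gamma\log|\Delta(\gamma)|=n(n-1)\log\rho$. Thus
\begin{equation}\label{eq:left}
\log\vol\Gamma-M-n^2\log\rho\lesssim\E_\gamma\log\int_Ne^{-\varphi(g\gamma g^{-1})}dg.
\end{equation}

We turn to the right-hand side of Proposition~\ref{prop:infinity}. By \eqref{eq:areas},
\[
\sum_{j=1}^{n-1}jw_j+\theta n(ln-L)\geq(\alpha+c_0)n^2-\sum_{j\in\cJ}(n-j)-o(n^2).
\]
By \eqref{eq:areas} and Lemma~\ref{lem:mean},
\[
\Sigma(y)+\Big(\sum_{j\in\cJ}(n-j)-\beta n^2\Big)\log\rho\lesssim L\,\E_zs(z).
\]
So Proposition~\ref{prop:infinity} yields
\begin{equation}\label{eq:right}
\E_\gamma\log\int_Ne^{-\varphi(g\gamma g^{-1})}dg\lesssim-2\Sigma(y)-2(\alpha+c_0-\beta)n^2\log\rho.
\end{equation}

When \eqref{eq:left} and \eqref{eq:right} are combined, the terms $\Sigma(y)$ cancel. As $c=1+\beta-\alpha$, we obtain
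\[
\log\vol\Gamma-c_0\Phi(y)\lesssim(2\alpha+\varepsilon)n^2\log R+\big(2(c-c_0)-1\big)n^2\log\rho.
\]
Finally $2n^2\log\rho\lesssim\Phi(y)$ by \eqref{eq:disc}. Since $c_0\leq c$, the statement follows from \eqref{eq:cell}.
\end{proof}

Convexity now frees $n$ from its dependence on $R$.

\begin{prop}\label{prop:all}
For every $\varepsilon>0$ there are $R_0$ and $n_0$ such that
\[
\rho^{n^2}J_R(\rho\omega)\leq R^{(2\alpha+\varepsilon)n^2}\qquad(n\geq n_0,\ R\geq R_0,\ 1\leq\rho\leq R).
\]
\end{prop}
\begin{proof}
We may assume that $\varepsilon\leq1$. Fix $\xi\in[0,1]$. By Theorem~\ref{thm:ber}, the function
\[
\tau\mapsto-\log\int_{\|\nu\|<1}e^{-c\,\Phi(e^{\xi\tau}\omega+e^\tau\nu)}\,d\nu
\]
is subharmonic on $\C$. It depends only on the real part of $\tau$, because $\Phi$ and the domain of integration are invariant under scalars of modulus $1$. It is therefore convex on the real line. Rescaling $\nu$, we see that
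\[
G(t)=\xi n^2t+\log J_{e^t}(e^{\xi t}\omega)
\]
is concave. By \eqref{eq:ball} we have $G(0)\geq-Cn^2$. By Proposition~\ref{prop:fixed}, for any $t_0>0$ we have $G(t_0)\leq((2\alpha+\varepsilon/2)t_0+C)n^2$ once $n$ is large in terms of $t_0$ and $\varepsilon$. Here $C$ depends only on $\varepsilon$, and the bounds are uniform in $\xi$. For $t\geq t_0$, concavity gives
\[
G(t)\leq\frac t{t_0}\,G(t_0)-\Big(\frac t{t_0}-1\Big)G(0)\leq\Big(2\alpha+\frac\varepsilon2+\frac{2C}{t_0}\Big)n^2t.
\]
It suffices to take $t_0=4C/\varepsilon$ and $R_0=e^{t_0}$.
\end{proof}

\subsection{Arbitrary eigenvalues}
In this subsection $n\geq2$ is fixed. For regular $\gamma$, let $\kappa(\gamma)=|\Delta(\gamma)|^{1/\binom n2}$ be the geometric mean of the distances between its entries. We shall compare $\gamma$ with a configuration on a circle of radius about $\kappa(\gamma)$. For a polynomial $f$, let $\|f\|$ be the largest modulus of its coefficients. We call $f\in\C[\gamma_1,\dots,\gamma_n]$ \emph{translation invariant} if it does not change when the same scalar is added to all variables.

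\begin{lem}\label{lem:poly}
Let $f\in\C[\gamma_1,\dots,\gamma_n]$ be symmetric, translation invariant, homogeneous of degree $D$, and of degree at most $d$ in each variable. Let $\gamma$ be regular and $\kappa=\kappa(\gamma)$. Then
\[
\sup_{|\gamma'-\gamma|\leq C}|f(\gamma')|\geq C^{-1}\|f\|\,\kappa^D\max\{1,\kappa\}^{-d},
\]
where $C$ depends only on $n$ and $d$.
\end{lem}
\begin{proof}
We may assume that $\|f\|=1$. We view $f$ as a function of the polynomial $\chi(z)=\prod_i(z-\gamma_i)=\sum_{j=0}^ne_jz^{n-j}$. After homogenizing with $e_0=1$, we have $f=\sum_\mu c_\mu e_0^{\mu_0}\cdots e_n^{\mu_n}$, where $\sum_j\mu_j=d$ and $\sum_jj\mu_j=D$.

We claim that for all real $t_0,\dots,t_{n-1}\geq0$ there is $\mu$ with
\begin{equation}\label{eq:monomial}
|c_\mu|\geq C^{-1}\qquad\text{and}\qquad\sum_{j=0}^{n-1}t_j(\mu_j-\mu_{j+1})\geq0.
\end{equation}
The polynomials $f$ under consideration form a compact set, and the non-zero coefficients of each of them stay bounded away from $0$ in a neighbourhood. So it is enough to find such a $\mu$ with $c_\mu\neq0$. As there are finitely many $\mu$, we may also assume that all $t_j$ are positive. The argument is a weighted form of the classical commutator computation for semi-invariants of binary forms. Translation invariance means that $f$ is killed by $\mathcal{E}=\sum_{j<n}(n-j)e_j\partial_{j+1}$, where $\partial_j=\partial/\partial e_j$. Rescaling the variables does not change the set of monomials of $f$, and turns $\mathcal{E}$ into $\sum_j\sqrt{t_j}\,e_j\partial_{j+1}$. Take the inner product on polynomials for which $\partial_j$ is adjoint to multiplication by $e_j$; distinct monomials are orthogonal for it. Then
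\[
[\mathcal{E},\mathcal{E}^*]=\sum_jt_j(e_j\partial_j-e_{j+1}\partial_{j+1}),\qquad\langle[\mathcal{E},\mathcal{E}^*]f,f\rangle=\langle\mathcal{E}^*f,\mathcal{E}^*f\rangle\geq0.
\]
Each monomial is an eigenvector of $[\mathcal{E},\mathcal{E}^*]$, with the sum in \eqref{eq:monomial} as eigenvalue. This proves the claim.

For $0\leq j\leq n$, choose a set $I_j$ of $j$ indices for which $F_j=|\Delta((\gamma_i)_{i\in I_j})|$ is maximal, and put $p_j=F_j/F_{j-1}$ for $j\geq1$. Taking the geometric mean over all sets of $j$ indices gives Fekete's inequality $F_j\geq\kappa^{\binom j2}$. We apply \eqref{eq:monomial} to $t_j=\log F_j-\binom j2\log\kappa$. Since $t_0=t_n=0$, summation by parts gives $\sum_{j\geq1}\mu_j(\log p_j-(j-1)\log\kappa)\geq0$. Hence
\begin{equation}\label{eq:fekete}
\prod_{j\geq1}p_j^{\mu_j}\geq\kappa^{D-(d-\mu_0)}\geq\kappa^D\max\{1,\kappa\}^{-d}.
\end{equation}

For $a\in\C^n$ with all $|a_j|\leq1$, consider the monic polynomial
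\[
\chi_a(z)=\chi(z)+\sum_{j=1}^na_jp_j\prod_{i\notin I_j}(z-\gamma_i).
\]
Its coefficient of $z^{n-j}$ is $p_ja_j$ plus an affine function of $a_1,\dots,a_{j-1}$. If $a_j$ is given weight $j$, the part of weight $D$ of $f(\chi_a)$ is thus obtained by substituting $p_ja_j$ for $e_j$. By Cauchy's estimate, there is $a$ such that
\[
|f(\chi_a)|\geq|c_\mu|\prod_{j\geq1}p_j^{\mu_j}.
\]
By the maximality of $F_{j-1}$, the residues of $p_j/\prod_{i\in I_j}(z-\gamma_i)$ have modulus at most $1$. So $\chi_a/\chi=1+\sum_ib_i/(z-\gamma_i)$ with $|b_i|\leq n$. By Rouch\'e's theorem, $\chi_a$ and $\chi$ have equally many roots in each component of the union of the discs $|z-\gamma_i|<n^2+1$. The roots of $\chi_a$ can therefore be listed in a vector $\gamma'$ with $|\gamma'-\gamma|\leq C$, and we conclude by \eqref{eq:fekete}.
\end{proof}

Let $J'_R$ be defined like $J_R$, with the condition $|\nu|<R$ in place of $\|\nu\|<R$. Clearly $J'_R\leq J_R$.

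\begin{prop}\label{prop:circle}
Let $R\geq1$, and let $\gamma$ be regular with $|\gamma|\leq R$. Put $\rho=\max\{1,\kappa(\gamma)/2\}$. Then $\rho\leq R$ and
\[
J'_R(\gamma)\leq C_nR^{18n}J'_R(\rho\omega).
\]
\end{prop}
\begin{proof}
Write $\kappa=\kappa(\gamma)\leq2R$. By Theorem~\ref{thm:ber}, the function $w=-\log J'_R$ is psh on $\C^n$. It is $C_n$-Lipschitz, and it is invariant under translations and under scalars of modulus $1$. Since $|\nu|^2=|\gamma+\nu|^2-|\gamma|^2$ is a unitary invariant of $\gamma+\nu$, the function $w$ is symmetric by \eqref{eq:jacobian}. The minors of $\ad_{\gamma+\nu}$ have degree at most $2n$ in each $\gamma_i$. So $e^w=O(|\gamma_i|^{4cn})$ as $\gamma_i\to\infty$, when $R$ and the other variables are fixed.

Apply Theorem~\ref{thm:hor} on the hyperplane $\sum_iz_i=0$ at the point $z^0=\kappa\omega/2$, and extend the resulting function to a translation invariant function $f$ on $\C^n$. Then $|f(z^0)|^2=e^{w(z^0)}$ and
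\begin{equation}\label{eq:f}
|f(z)|^2\leq C_ne^{w(z)}(R+|z|)^{6n}\qquad(z\in\C^n).
\end{equation}
By Liouville's theorem, $f$ is a polynomial of degree at most $6n$ in each variable. The right-hand side of \eqref{eq:f} is invariant under scalars of modulus $1$, so every homogeneous component of $f$ satisfies \eqref{eq:f} too. One of these components, say $f_D$ of degree $D$, satisfies $\|f_D\|^2\kappa^{2D}\geq C_n^{-1}e^{w(z^0)}$.

Let $\widetilde f$ be the product of the $n!$ polynomials obtained from $f_D$ by permuting the variables. By compactness, $\|\widetilde f\|\geq C_n^{-1}\|f_D\|^{n!}$. We apply Lemma~\ref{lem:poly} to $\widetilde f$, and then \eqref{eq:f} to each of its factors. This gives
\[
C_n^{-1}R^{-12n}e^{w(z^0)}\leq\sup_{|\gamma'-\gamma|\leq C_n}|\widetilde f(\gamma')|^{2/n!}\leq C_nR^{6n}e^{w(\gamma)}.
\]
As $|w(z^0)-w(\rho\omega)|\leq C_n$, the proposition follows.
\end{proof}

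\subsection{Proof of Theorem~\ref{thm:D}}
Let $R_0$ and $n_0$ be as in Proposition~\ref{prop:all}. We may assume that $R\geq R_0$. For $\gamma$ and $\rho$ as in Proposition~\ref{prop:circle}, we have $|\Delta(\gamma)|^2\leq C_n\rho^{n^2}$. So, for $n\geq n_0$,
\[
|\Delta(\gamma)|^2J'_R(\gamma)\leq C_nR^{18n}\rho^{n^2}J_R(\rho\omega)\leq C_nR^{(2\alpha+\varepsilon)n^2+18n}.
\]
By \eqref{eq:weyl},
\[
\int_{|x|<R}e^{-c\,\Phi(x)}\,dx\leq C_n\int_{|\gamma|<R}|\Delta(\gamma)|^2J'_R(\gamma)\,d\gamma\leq C_nR^{(2\alpha+\varepsilon)n^2+20n}.
\]
This proves the theorem for $n\geq\max\{n_0,20/\varepsilon\}$.\qed

\section{Applications to Adjoint Orbits over Finite Rings}\label{sec:appl}
\subsection{From complex to $\pp$-adic integrals}
The following standard consequence of resolution of singularities goes back to Igusa and Denef. For a finite set $\mathbf f$ of polynomials, $\|\mathbf f\|$ now denotes the pointwise maximum of their absolute values. The absolute value on $\oo$ is normalized so that a uniformizer has absolute value $q^{-1}$, and $\oo$ has measure $1$.

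\begin{lem}\label{lem:transfer}
Let $\mathbf f_1,\dots,\mathbf f_k$ be finite non-empty sets of non-zero polynomials in $m$ variables over $\Z$, and let $s_1,\dots,s_k$ be real numbers. If $\prod_i\|\mathbf f_i\|^{2s_i}$ is locally integrable on $\C^m$, then $\int_{\oo^m}\prod_i\|\mathbf f_i\|^{s_i}$ is finite for every $\oo$. It is bounded independently of $\oo$ if the residue characteristic is large enough.
\end{lem}
\begin{proof}
Choose a simultaneous log resolution over $\Q$ of the ideals generated by the $\mathbf f_i$. For a component $E$ of its normal crossings divisor, let $N_{i,E}$ be the order of $\mathbf f_i$ along $E$, and let $\nu_E-1$ be the order of the Jacobian. Local integrability over $\C$ means that all the numbers $\lambda_E=\nu_E+\sum_is_iN_{i,E}$ are positive. On the resolution, the $\pp$-adic integral is a finite sum of integrals of monomials with exponents $\lambda_E-1$, so it converges. In large residue characteristic the resolution has good reduction, and the integral equals
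\[
q^{-m}\sum_Ic_I\prod_{E\in I}\frac{q-1}{q^{\lambda_E}-1}.
\]
Here $c_I$ counts the $\F_q$-points lying on exactly the components in $I$ (see \cite[Section 3]{Den}). This sum is bounded because $c_I=O(q^{m-|I|})$.
\end{proof}

For $x\in\gl_n(\oo_r)$, let $|\im\ad_x|$ be the cardinality of $[x,\gl_n(\oo_r)]$. We put
\[
Z_r(c)=\sum_{x\in\gl_n(\oo_r)}|\im\ad_x|^{-c}.
\]

\begin{prop}\label{prop:padic}
Let $(c,\alpha)$ be as in Theorem~\ref{thm:D}, let $\varepsilon>0$, and let $n$ be large in terms of $\varepsilon$. For every $\oo$ there is $C$ such that $Z_r(c)\leq Cq^{(\alpha+\varepsilon)n^2r}$ for all $r\in\N$. The constant is independent of $\oo$ in large residue characteristic.
\end{prop}
\begin{proof}
Let $\mathbf f(x,t)$ consist of the non-zero polynomials $t^{n^2-k}M(x)$, where $M$ is a minor of $\ad_x$ of size $k\geq0$. Over $\C$, the function $|t|^{-2n^2}\|\mathbf f(x,t)\|^2$ is within a constant factor of $e^{\Phi(x/t)}$. By Theorem~\ref{thm:D}, for every $B>0$ and $0<|t|\leq B$,
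\[
\int_{|x|<B}e^{-c\,\Phi(x/t)}\,dx=O\big(|t|^{2(1-\alpha-\varepsilon/2)n^2}\big).
\]
Let $\sigma=(1-\alpha-\varepsilon)n^2$. It follows that the square of $|t|^{cn^2-\sigma-1}\|\mathbf f(x,t)\|^{-c}$ is locally integrable on $\gl_n(\C)\times\C$.

If $t\in\oo$ has valuation $r$ and $x\in\gl_n(\oo)$, the theory of elementary divisors shows that $|t|^{-n^2}\|\mathbf f(x,t)\|$ is the cardinality of the image of $\ad_x$ on $\gl_n(\oo_r)$. The corresponding $\pp$-adic integral is therefore
\[
(1-q^{-1})\sum_{r\geq0}q^{(\sigma-n^2)r}Z_r(c),
\]
and we conclude by Lemma~\ref{lem:transfer}.
\end{proof}

The sums $Z_r(c)$ count orbits with weights. Indeed, the stabilizer of $x\in\gl_n(\oo_r)$ is the group of units of the ring $\ker\ad_x$. Modulo its radical, this ring is a product of matrix algebras over finite fields, whose sizes add up to at most $n$. The proportion of units is thus at least $2^{-n}$, and the same holds for $\gl_n(\oo_r)$ itself. So the cardinality of the orbit of $x$ is within a factor $2^n$ of $|\im\ad_x|$. For $c>0$, summing over the adjoint orbits $\mathcal O$ in $\gl_n(\oo_r)$, we get
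\begin{equation}\label{eq:orbits}
\sum_{\mathcal O}|\mathcal O|^{1-c}\leq2^{cn}Z_r(c).
\end{equation}

\subsection{The lower bound}
For completeness we give a version of the construction in \cite[Section 8]{LL}.

\begin{prop}\label{prop:lower}
For all $n,r\in\N$, we have $k_n(\oo_r)\geq\frac14q^{\lfloor n/2\rfloor^2\lfloor r/3\rfloor}$.
\end{prop}
\begin{proof}
The number $k_n(\oo_r)$ is non-decreasing in $r$. It is also non-decreasing in $n$, by the Krull--Schmidt theorem for finite $\oo_r[X]$-modules. We may thus assume that $n=2m$ and $r=3k$ with $m,k\in\N$. Consider the following sets of matrices over $\oo_r$, with blocks of size $m$:
\[
\mathcal L_0=\begin{pmatrix}\oo&\oo\\\pp^k&\oo\end{pmatrix},\qquad
\mathcal L_1=\begin{pmatrix}\pp^k&\oo\\\pp^{2k}&\pp^k\end{pmatrix},\qquad
\mathcal L_2=\begin{pmatrix}\pp^{2k}&\pp^k\\0&\pp^{2k}\end{pmatrix}.
\]
With $Q=q^{km^2}$, their cardinalities are $Q^{11}$, $Q^8$ and $Q^4$. Let $\mathcal X$ be the set of $x\in\mathcal L_1$ whose upper right block is invertible, so that $|\mathcal X|\geq Q^8/4$.

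Modulo $\pp^k$, the image of every $x\in\mathcal X$ is spanned by the first $m$ basis vectors. Hence a matrix conjugating one element of $\mathcal X$ to another lies in $\mathcal L_0$. Since $\mathcal L_1\mathcal L_1\subseteq\mathcal L_2$, each $x\in\mathcal X$ commutes with at least $Q^4$ elements $y\in\mathcal L_1$. These are nilpotent, so the matrices $1+y$ belong to the stabilizer of $x$. It follows that an orbit meets $\mathcal X$ in at most $Q^7$ elements. Thus $1+\mathcal X$ meets at least $Q/4$ conjugacy classes.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
Let $\varepsilon>0$, let $n$ be large in terms of $\varepsilon$, and put $X=q^{n^2r}$. By Proposition~\ref{prop:padic} and \eqref{eq:orbits},
\begin{equation}\label{eq:moments}
\sum_{\mathcal O}|\mathcal O|^{1/16}\leq CX^{1/8+\varepsilon},\qquad\sum_{\mathcal O}|\mathcal O|^{-1/32}\leq CX^{1/16+\varepsilon}.
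\end{equation}
For every $\delta\geq0$ it follows that
\begin{equation}\label{eq:tails}
\begin{aligned}
\#\{\mathcal O\mid|\mathcal O|\geq X^{2/3+\delta}\}&\leq CX^{1/12+\varepsilon-\delta/16},\\
\#\{\mathcal O\mid|\mathcal O|\leq X^{2/3-\delta}\}&\leq CX^{1/12+\varepsilon-\delta/32}.
\end{aligned}
\end{equation}
The case $\delta=0$, together with Proposition~\ref{prop:lower}, proves Theorem~\ref{thm:A}.

Now let $\delta>0$ and $\varepsilon=\delta/100$. For large $n$, Proposition~\ref{prop:lower} gives $k_n(\oo_r)\geq C^{-1}X^{1/12-\varepsilon}$, with $C$ independent of $r$. As conjugacy classes are adjoint orbits, \eqref{eq:tails} proves Theorem~\ref{thm:B} for orbits and for classes.

\subsubsection{Characters}
There are $k_n(\oo_r)$ irreducible characters $\chi$ of $\GL_n(\oo_r)$. It is therefore enough to prove \eqref{eq:moments} with the numbers $\chi(1)^2$ in place of the numbers $|\mathcal O|$.

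Fix $e\in\N$ so large that the congruence subgroup $K=1+\pp^e\gl_n(\oo)$ is potent and saturable. The Kirillov orbit method (see \cite{GS} and \cite[Section 2]{AKOV}) gives a bijection between the irreducible characters $\psi$ of $K$ and the co-adjoint orbits $\Omega$ in the Pontryagin dual of $\pp^e\gl_n(\oo)$. Here $\psi(1)^2=|\Omega|$ is the index of the radical of the form $\lambda([\cdot,\cdot])$, for any $\lambda\in\Omega$.

Let $r>2e$, and let $K_r$ be the image of $K$ in $\GL_n(\oo_r)$. The characters of $K_r$ correspond to the $\lambda$ that are trivial on $\pp^r\gl_n(\oo)$. The trace form identifies these $\lambda$ with the elements $x\in\gl_n(\oo_{r-e})$, and the index above becomes the cardinality of the image of $\ad_x$ on $\gl_n(\oo_{r-2e})$. Summing over the irreducible characters of $K_r$, we obtain
\[
\sum_\psi\psi(1)^{2(1-c)}=q^{en^2}Z_{r-2e}(c).
\]
The index of $K_r$ in $\GL_n(\oo_r)$ does not depend on $r$. By Clifford theory, each $\chi$ lies above some $\psi$ with $\chi(1)/\psi(1)$ bounded, and boundedly many $\chi$ lie above each $\psi$. So $\sum_\chi\chi(1)^{2(1-c)}\leq CZ_{r-2e}(c)$, and Proposition~\ref{prop:padic} completes the proof.\qed

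\subsection{Proof of Theorem~\ref{thm:C}}
Let $\varepsilon>0$ and let $n$ be large. We combine the two cases of Theorem~\ref{thm:D} by H\"older's inequality, with weights $1/3$ and $2/3$. After rescaling, this gives
\[
\int_{|x|<1}e^{-\Phi(Rx)}\,dx\leq C_nR^{-2(11/12-\varepsilon)n^2}\qquad(R\geq1).
\]
Moreover $e^{-\Phi(Rx)}$ is equal to the Gaussian integral $\int\exp(-\pi|y|^2-\pi R^2|[x,y]|^2)\,dy$. Hence the pairs with $|x|<1$, $|y|<1$ and $|[x,y]|<1/R$ form a set of volume at most $C_nR^{-2(11/12-\varepsilon)n^2}$. As the equations of $\mathcal C_n$ are homogeneous, we obtain $\lct(\mathcal C_n)\geq(11/12-\varepsilon)n^2$.

Conversely, let $0<\sigma<\lct(\mathcal C_n)$ and fix $\oo$. By Lemma~\ref{lem:transfer}, the number of commuting pairs in $\gl_n(\oo_r)$ is $O(q^{(2n^2-\sigma)r})$. This number equals $q^{n^2r}Z_r(1)$, which is at least $2^{-n}q^{n^2r}a_n(\oo_r)$ by \eqref{eq:orbits}. Proposition~\ref{prop:lower} now gives $\sigma\leq n^2-\lfloor n/2\rfloor^2/3$.\qed

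\end{document}
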